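# The Harder–Narasimhan bound for fibered Yang–Mills functionals is sharp for every finite p, but not for p = ∞

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finski bounded the $L^p$ norms of the horizontal mean curvature of a polarized fibration from below by the Harder–Narasimhan slopes of its direct images. He conjectured that these bounds are sharp for all $1\le p\le\infty$, and proved this for $p=1$. We prove the conjecture for every finite $p$ and disprove it for $p=\infty$. We also construct a slope-stable fibration with no geodesic-Einstein metric, even approximately in the uniform norm. The positive result uses a parabolic version of K.-R. Wu's comparison between the Wess–Zumino–Witten and Hermitian–Yang–Mills equations.

## 1. Introduction

Let $\pi:X\to B$ be a holomorphic submersion of compact connected complex manifolds, with connected fibres $X_y$ of dimension $n\geq1$ and $\dim B=m\geq1$. Let $\omega_B$ be a Kähler form with $\int_B\omega_B^m=1$. Let $(L,h_0)$ be a Hermitian line bundle on $X$ whose Chern form $\omega_0$ is positive on the fibres. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and
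$$\omega_\varphi=\omega_0+dd^c\varphi,\qquad \mathcal H=\{\varphi\in C^\infty(X,\mathbb R):\omega_\varphi>0\text{ on the fibres}\}.$$
With $V=\int_{X_y}\omega_0^n$, define the probability measure $\mu_\varphi$ and the *horizontal mean curvature* $K(\varphi)$ by
$$\mu_\varphi=\frac{\omega_\varphi^n\wedge\pi^*\omega_B^m}{V},\qquad K(\varphi)=\frac{\omega_\varphi^{n+1}\wedge\pi^*\omega_B^{m-1}}{(n+1)\,\omega_\varphi^n\wedge\pi^*\omega_B^m}.$$
The equation $K=0$ is the Wess–Zumino–Witten equation of [Wu]. Metrics with constant $K$ are called *geodesic-Einstein* [FLW] or *fibered Einstein* [F1].

For large $k$, let $E_k=\pi_*L^k$, a vector bundle of rank $N_k$. Let $\eta_k$ be the probability measure on $\mathbb R$ that records its $N_k$ Harder–Narasimhan slopes divided by $k$. Degrees are taken against $\omega_B^{m-1}$.

### Previous results

The following are Theorems 1.5, 1.7 and 1.10 of Finski [F1], in the arXiv numbering. The first extends work of H. Chen [Ch].

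* **(F1)** The measures $\eta_k$ converge weakly to a probability measure $\eta$. The minimum and maximum of $\operatorname{supp}\eta_k$ converge to real numbers $\eta_{\min}$ and $\eta_{\max}$.
* **(F2)** For $\varphi\in\mathcal H$, $c\in\mathbb R$ and $1\le p<\infty$,
$$\int_X|K(\varphi)-c|^p\,d\mu_\varphi\ge\int_{\mathbb R}|x-c|^p\,d\eta .$$
Moreover $\min K(\varphi)\le\eta_{\min}$ and $\max K(\varphi)\ge\eta_{\max}$.
* **(F3)** $\sup_{\varphi\in\mathcal H}\min_X K(\varphi)=\eta_{\min}$.

**Conjecture (Finski [F1]).** For all $c\in\mathbb R$ and $1\le p<\infty$,
$$\inf_{\varphi\in\mathcal H}\int_X|K(\varphi)-c|^p\,d\mu_\varphi=\int_{\mathbb R}|x-c|^p\,d\eta,$$
$$\inf_{\varphi\in\mathcal H}\sup_X|K(\varphi)-c|=\max\{|\eta_{\min}-c|,|\eta_{\max}-c|\}.$$

The second identity would imply a nonlinear Kobayashi–Hitchin correspondence, also conjectured in [F1]: if $\eta_{\min}=\eta_{\max}$, then $K$ can be made uniformly arbitrarily close to a constant.

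The conjecture holds for projectivized vector bundles [F1], and Finski proved the case $p=1$ in general [F2]. To my knowledge, the general case was open for every $p>1$. The recent papers [Z] concern the different question of lower bounds for the associated energy.

### New results

**Theorem A.** *There is a sequence $\varphi_j\in\mathcal H$ such that $K(\varphi_j)_*\mu_{\varphi_j}\to\eta$ in the Wasserstein distance $W_p$ for every $p<\infty$, and $\min K(\varphi_j)\to\eta_{\min}$. In particular, the conjecture holds for every finite $p$ and every $c$, with a single minimizing sequence.*

When $m=n=1$, let $F$ be the class of a fibre. Following [FLW, F1], call $(X,L)$ *semistable* if
$$\frac{L\cdot Y}{F\cdot Y}\ge\frac{L^2}{2\,L\cdot F}$$
for every irreducible curve $Y$ dominating $B$. Call it *stable* if these inequalities are all strict. Semistability is equivalent to $\eta_{\min}=\eta_{\max}$ [F1, Theorem 1.3 and Remark 1.8].

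**Theorem B.** *In each case below there is a nef, relatively ample line bundle $L$ on a product of curves $X=B\times C\to B$ such that*
$$\eta_{\min}=\eta_{\max}=0,\qquad\text{but}\qquad\max_XK(\varphi)\ge1\quad\text{for all }\varphi\in\mathcal H.$$

1. *$B$ has genus $1$ and $C$ has genus $2$. Here $\inf_\varphi\sup_X|K(\varphi)-c|=\max\{|c|,|1-c|\}$ for all $c$.*
2. *$B$ has genus $16$ and $C$ has genus $41$. Here $(X,L)$ is stable.*

So the conjecture fails for $p=\infty$. The conjectured Kobayashi–Hitchin correspondence also fails, even for stable fibrations.

Theorem A rests on the following existence theorem. Write $\rho(\varphi)=d\mu_\varphi/d\mu_0$.

**Theorem C.** *For each $\delta\in(0,1]$ the flow*
$$\dot\varphi=K(\varphi)+\delta\log\rho(\varphi),\qquad\varphi|_{t=0}=0,\tag{1}$$
*has a smooth solution $\varphi^\delta_t\in\mathcal H$ for all $t\ge0$, and $\min K(0)\le\dot\varphi\le\max K(0)$. For every $T$ there is $C_T$, independent of $\delta$, such that for $t\le T$ we have $|K(\varphi^\delta_t)|\le C_T$ on $X$ and $\omega_{\varphi_t^\delta}\le C_T\omega_0$ on the fibres.*

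For $\delta=0$, equation (1) is, up to a constant, the degenerate geodesic-Einstein flow of [Wan].

### Method

Wu [Wu] treats a Dirichlet problem over a domain in $\mathbb C^m$. His idea is that $K\ge0$ means subharmonicity on holomorphic graphs, and that this trace condition passes in both directions between $L$ and $E_k$. One direction is a trace version of Berndtsson's theorem. The other uses the Fubini–Study map.

We use the graph description to prove Theorem C. We then use both directions to compare (1) with Donaldson's heat flow on $E_k$ over arbitrarily long times. Dequantizing almost optimal metrics on $E_k$ is also the starting point of [F2]. Comparing the escape rate of a convex gradient flow with the infimum of its gradient is familiar from the Calabi functional [X].

The obstruction in Theorem B is symplectic. It comes from Taubes's inequality [T], applied with the orientation of $X$ reversed.

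## 2. Proof of Theorem C

We identify a real form $\frac{i}{2\pi}g_{a\bar b}\,dx^a\wedge d\bar x^b$ with the Hermitian form $g$. Let $g$, $g_0$, $b$ correspond to $\omega_\varphi$, $\omega_0$, $m\omega_B$. For a $(1,1)$-form $\alpha$ on $B$, put
$$\Lambda\alpha=\alpha\wedge\omega_B^{m-1}/\omega_B^m=b^{i\bar j}\alpha_{i\bar j}.$$
Throughout, $R=\max|K(0)|$.

A *lift* at $x\in X$ is a complex linear map $A:T_{\pi(x)}B\to T_xX$ with $d\pi\circ A=\mathrm{id}$. Equivalently, it is the differential of a local holomorphic section through $x$. Write $A_i=A(\partial/\partial z^i)$. Let $v$ be the lift that is $g$-orthogonal to the fibre. Completing the square gives
$$q(A):=b^{i\bar j}g(A_i,\bar A_j)=K(\varphi)+|A-v|_g^2,\tag{2}$$
where $|a|_g^2=b^{i\bar j}g(a_i,\bar a_j)$ for $a$ with vertical values. Thus $K=\min_Aq(A)$, as in [Wu, Lemma 4.1]. In particular, $K$ is monotone in $g$.

**Step 1: linearization.** Around any point $x$ choose coordinates $(z,w)$ with $\pi(z,w)=z$, such that $b_{i\bar j}=\delta_{ij}$ and $db_{i\bar j}=0$ at $x$. These charts can be chosen with bounds on the fixed data that are uniform in $x$. Write $g_{a\bar b}=\Phi_{a\bar b}$, where $\Phi$ is $\varphi$ plus a local potential of $\omega_0$. Equation (1) becomes
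$$\dot\Phi=b^{i\bar j}(z)\,c_{i\bar j}+\delta\log\det(g_{\alpha\bar\beta})-\delta f .$$
Here Greek indices are vertical, $c_{i\bar j}=g(v_i,\bar v_j)$ is the Schur complement of the vertical block, and $f=\log\det (g_{0,\alpha\bar\beta})$.

If $e_\alpha$ is a vertical $g$-orthonormal frame, the linearization at $x$ is
$$\mathcal Lu=\sum_i u_{v_i\bar v_i}+\delta\sum_\alpha u_{e_\alpha\bar e_\alpha},$$
where the subscripts denote values of the complex Hessian. This operator is elliptic, so (1) has a solution on a maximal interval $[0,T_*)$. Since $(\partial_t-\mathcal L)\dot\varphi=0$, we have $\min K(0)\le\dot\varphi\le\max K(0)$. Hence $|\varphi_t|\le Rt$.

Fix $C_0$ such that $\gamma=g_0+C_0\pi^*b>0$, and put
$$\mathcal T=\sum_i|v_i|_\gamma^2+\delta\sum_\alpha|e_\alpha|^2_\gamma .$$
Then $\mathcal T$ is bounded below by a fixed positive constant, and $|\mathcal Lu|\le C|dd^cu|_\gamma\mathcal T$ for every $u$. Also
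$$(\partial_t-\mathcal L)\varphi=\delta\log\rho-n\delta+\mathcal T-C_0m.$$
Apply $\log s\le s/2$ to the vertical eigenvalues of $g_0$ relative to $g$. This gives $\delta\log\rho\ge-\mathcal T/2$. So $\chi=\varphi+(n+C_0m)t$ satisfies
$$(\partial_t-\mathcal L)\chi\ge\mathcal T/2.\tag{3}$$

Let $\xi$ be a $(1,0)$ vector field with constant coefficients in the chart. Differentiating the equation twice gives, at $x$,
$$(\partial_t-\mathcal L)\Phi_{\xi\bar\xi}=-Q(\xi)+(b^{i\bar j})_{\xi\bar\xi}\,c_{i\bar j}-\delta f_{\xi\bar\xi},\tag{4}$$
where
$$Q(\xi)=\sum_{i,\alpha}\Big(|(\xi g)(v_i,\bar e_\alpha)|^2+|(\xi g)(e_\alpha,\bar v_i)|^2\Big)+\delta\sum_{\alpha,\beta}|(\xi g)(e_\alpha,\bar e_\beta)|^2 .$$
To check (4), make a linear change of coordinates, fixing $z$, so that $g_{i\bar\alpha}=0$ and $g_{\alpha\bar\beta}=\delta_{\alpha\beta}$ at the point and time considered. Then differentiate the Schur complement and the determinant.

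Fix $T<\infty$ and work on $[0,T']$ with $T'<\min(T,T_*)$. In Steps 2 and 3, constants may depend on $T$, but not on $T'$ or $\delta$.

**Step 2: the vertical estimate.** We follow the Aubin–Yau argument. Maximize
$$W=\log\frac{g(\xi,\bar\xi)}{g_0(\xi,\bar\xi)}-\lambda\chi$$
over points, times and nonzero vertical vectors $\xi$. Suppose the maximum occurs at a time $t>0$. Normalize $g_0(\xi,\bar\xi)=1$ there, extend $\xi$ with constant coefficients, and put $u=\Phi_{\xi\bar\xi}$.

Since $\partial_au=\xi g_{a\bar\xi}$, the Cauchy–Schwarz inequality gives
$$\sum_i|v_iu|^2+\delta\sum_\alpha|e_\alpha u|^2\le u\,Q(\xi).$$
The middle term of (4) vanishes because $\xi$ is vertical. Therefore $(\partial_t-\mathcal L)\log u\le C/u$, and by (3),
$$0\le(\partial_t-\mathcal L)W\le C/u+C\mathcal T-\lambda\mathcal T/2 .$$
For a fixed large $\lambda$ this forces $u\le1$. If the maximum occurs at $t=0$, then $u=1$. Since $\chi$ is bounded, we obtain a constant $M\geq1$ with
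$$g\le Mg_0\ \text{ on the fibres},\qquad K=\dot\varphi-\delta\log\rho\ge-C.\tag{5}$$

**Step 3: the horizontal estimate.** Let $A^0$ be the $g_0$-orthogonal lift. Put
$$S=q(A^0),\qquad \Sigma=\max\Big\{1,\max_{X\times[0,T']}S\Big\}.$$
By (2) and (5), $|A^0-v|_g^2=S-K\le C\Sigma$. For a lift $A$, write $a=A-A^0$ and $|a|=|a|_{g_0}$. Then
$$q(A)-S\le C\sqrt\Sigma\,|a|+M|a|^2.\tag{6}$$
For parameters $\Gamma\ge2M$ and $\lambda>0$, consider the following functions of a point, a time and a lift:
$$Y=q(A)-\Gamma|a|^2,\qquad W=e^{-\kappa t}Y-\lambda\chi .$$
The constant $\kappa\geq 0$ depends only on $b$ and is chosen below. The other constants in this step do not depend on $\Gamma$ or $\lambda$.

By (6), $W$ attains its maximum. At a maximum point $Y(A)\ge Y(A^0)=S$, so (6) gives
$$\Gamma|a|^2\le C\Sigma/\Gamma.\tag{7}$$

Suppose the maximum occurs at a time $t>0$. Extend each $A_i$ with constant coefficients, which defines a lift at all nearby points. Put $\beta^{i\bar j}=\sum_k\partial_k\partial_{\bar k}b^{i\bar j}$. At the maximum point,
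$$\mathcal Lb^{i\bar j}=\sum_k(b^{i\bar j})_{A_k\bar A_k}=\beta^{i\bar j}.$$
Sum (4) over $\xi=A_k$, and use $db^{i\bar j}=0$ and $Q\ge0$. We get
$$(\partial_t-\mathcal L)q(A)\le-\beta^{i\bar j}\big(g(A_i,\bar A_j)-c_{i\bar j}\big)+C(1+|a|^2).$$
The matrix in parentheses equals $g(A_i-v_i,\overline{A_j-v_j})$. It is semipositive with trace $q(A)-K$. Taking $\kappa$ to be a bound for the operator norm of $\beta$, we obtain
$$(\partial_t-\mathcal L)q(A)\le\kappa\,(q(A)-K)+C(1+|a|^2).$$

The function $|a|^2$ is independent of time, and $|\mathcal L|a|^2|\le C(1+|a|^2)\mathcal T$. Using (5), (7) and the lower bound for $\mathcal T$,
$$(\partial_t-\mathcal L-\kappa)Y\le C\,\Gamma(1+|a|^2)\mathcal T\le C_1(\Gamma+\Sigma/\Gamma)\mathcal T .$$
Choose $\lambda=4C_1(\Gamma+\Sigma/\Gamma)$. Then (3) gives $(\partial_t-\mathcal L)W<0$, a contradiction.

So the maximum occurs at $t=0$, where $W=K(0)+(1-\Gamma)|a|^2\le R$. Evaluating $W$ at $A=A^0$ now gives
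$$\Sigma\le C_2(1+\Gamma+\Sigma/\Gamma).$$
Take $\Gamma=\max(2M,2C_2)$. We conclude that
$$K+|A^0-v|_g^2=S\le C.\tag{8}$$

**Step 4: continuation.** Fix $\delta$ and suppose $T_*<\infty$. By (8), $\delta\log\rho=\dot\varphi-K\ge-C$. Together with (5), this bounds the vertical part of $g$ below by a positive multiple of $g_0$ on $[0,T_*)$. Then (8) bounds $v$.

For a positive matrix $G$ we have $\log\det G=\min_{P>0}\big(\operatorname{tr}PG-\log\det P-n\big)$, attained at $P=G^{-1}$. By this and (2), $\Phi$ solves in each chart
$$\dot\Phi=\min_{(A,P)}\Big[b^{i\bar j}\Phi_{A_i\bar A_j}+\delta P^{\alpha\bar\beta}\Phi_{\alpha\bar\beta}-\delta(\log\det P+n+f)\Big].$$
Here $(A,P)$ ranges over a fixed compact set of constant lifts and positive definite matrices.

This is a uniformly parabolic Bellman equation with uniformly smooth coefficients, and $\Phi$ is bounded. The interior Evans–Krylov estimate for such equations [Kr, Wg] bounds $\varphi$ in $C^{2+\alpha,1+\alpha/2}$ on $X\times[T_*/2,T_*)$. Schauder estimates applied to (1) then bound all derivatives. So $\varphi_t$ converges smoothly to an element of $\mathcal H$ as $t\to T_*$, and the flow extends.

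Hence $T_*=\infty$. The asserted bounds are (5) and (8). ∎

The function $r|\log r|^p$ is bounded on $(0,M^n]$, and $\mu_\varphi=\rho\mu_0$. So for $t\le T$ and $p<\infty$,
$$\|K(\varphi^\delta_t)-\dot\varphi^\delta_t\|_{L^p(\mu_{\varphi_t^\delta})}\le C_{T,p}\,\delta,\qquad K(\varphi^\delta_t)\ge\min K(0)-C_T\delta.\tag{9}$$

## 3. Quantization

Let $\bar\eta_k,\bar\eta$ be the means of $\eta_k,\eta$, and let $\sigma_k^2,\sigma^2$ be their second moments. By (F1), $\bar\eta_k\to\bar\eta$ and $\sigma_k\to\sigma$. Taking $p=1$ and $c\to\pm\infty$ in (F2) gives
$$\int_XK(\varphi)\,d\mu_\varphi=\bar\eta\qquad(\varphi\in\mathcal H).\tag{10}$$

### 3.1 Standard facts

For an endomorphism $U$ of $E_k$, put $\tau U=N_k^{-1}\operatorname{tr}U$ and $\langle U\rangle=\int_B\tau U\,\omega_B^m$. If $U$ is self-adjoint for some metric, put $\|U\|=\langle U^2\rangle^{1/2}$.

For a metric $G$ with Chern curvature $\Theta_G$, put $\mathcal K(G)=\frac1k\Lambda\frac{i}{2\pi}\Theta_G$. By Chern–Weil theory, $\langle\mathcal K(G)\rangle=\bar\eta_k$. For two metrics, define $U(G,G')$ by $G'=Ge^{-kU(G,G')}$. For a path of metrics, put $D_t=-\frac1kG_t^{-1}\dot G_t$.

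* **(V1)** If $G''\ge e^{-kC}G'$, the ordered eigenvalues of $U(G,G'')$ exceed those of $U(G,G')$ by at most $C$. This is the min–max principle, and $U(G,G')=-U(G',G)$ gives the analogue in the first argument. Also $\tau U(G_0,G_T)=\int_0^T\tau D_t\,dt$ and $\|U(G_0,G_T)\|\le\int_0^T\|D_t\|\,dt$.
* **(V2)** Donaldson's functional is path independent and convex along the paths $Ge^{-ktU}$ ([D1], [Ko, Ch. VI]). Consequently every smooth path satisfies
$$\int_s^T\langle D_t\,\mathcal K(G_t)\rangle\,dt\le\langle U(G_s,G_T)\,\mathcal K(G_s)\rangle .$$
* **(V3)** Donaldson's heat flow $D_t=\mathcal K(H_t)$ exists for all time from any initial metric, and $\|\mathcal K(H_t)\|$ is nonincreasing ([D1], [Ko, Ch. VI]).
* **(V4)** $\inf_H\|\mathcal K(H)\|=\sigma_k$. This is due to Atiyah–Bott on curves, Daskalopoulos–Wentworth on surfaces, and Jacob and Sibley in general. See [Si] or [LZZ, Theorem 1.3].

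For $\varphi\in\mathcal H$, define a metric on $E_l$ by
$$G_l(\varphi)(s,s)=V^{-1}\int_{X_y}|s|^2_{h_0^l}\,e^{-l\varphi}\,\omega_0^n .$$
Inserting a real function $u$ into this integral defines the Toeplitz operator $T_l(u)=T_{l,\varphi}(u)$. Its operator norm is at most $\sup|u|$. Along a path $G_l(\varphi_t)$ we have $D_t=T_l(\dot\varphi_t)$.

The Bergman and Toeplitz expansions [MM, Theorems 4.1.1 and 7.4.1] give, for smooth $u,u'$,
$$\tau\big(T_l(u)T_l(u')\big)\longrightarrow V^{-1}\int_{X_y}uu'\,\omega_\varphi^n\qquad(l\to\infty).\tag{11}$$
The left side is bounded by $\sup|u|\sup|u'|$, so (11) can be integrated in $y$ and along paths. Finally put
$$U_l(\varphi)=U(G_l(0),G_l(\varphi)),\qquad d(\varphi)=\limsup_{l\to\infty}\|U_l(\varphi)\|.$$

### 3.2 From $L$ to the direct images

**Lemma 1.** *Let $\varphi_t$ be a smooth path in $\mathcal H$ with $\varphi_0=0$ and $|\dot\varphi_t|\le R$. For $0\le s\le T$,*
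$$\int_s^T\!\!\int_X\dot\varphi_t\,K(\varphi_t)\,d\mu_{\varphi_t}\,dt\le\|K(\varphi_s)\|_{L^2(\mu_{\varphi_s})}\,\big(d(\varphi_T)+Rs\big).$$

*Proof.* Write $L^l=(L^l\otimes K_{X/B}^{-1})\otimes K_{X/B}$. The fibre volume form $\omega_0^n/V$ defines a metric on $K_{X/B}^{-1}$; let $\theta$ be its Chern form. For large $l$, the form $l\omega_\varphi+\theta$ is positive on the fibres.

Berndtsson's curvature formula [B] says that, in each base direction, the curvature of $G_l(\varphi)$ is at least the Toeplitz operator of the horizontal part of $l\omega_\varphi+\theta$ in that direction. Fibrewise positivity suffices here, since locally one can add a weight pulled back from the base. Taking the trace over base directions, as in the proof of [Wu, Theorem 2.1], gives
$$Z_l:=\mathcal K(G_l(\varphi))-T_l(K(\varphi))\ge-C/l,$$
with $C$ uniform along the path.

By (10) and (11), $\langle Z_l\rangle=\bar\eta_l-\langle T_l(K(\varphi))\rangle\to0$. Hence $\langle|Z_l|\rangle\le\langle Z_l\rangle+2C/l$ tends to $0$, boundedly along the path.

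Apply (V2) to $G_t=G_l(\varphi_t)$. The operator norms of $D_t$ and $U(G_s,G_T)$ are bounded independently of $l$. So on both sides we may replace $\mathcal K$ by $T_l(K)$, at a cost $o(1)$. By (11), the left side then converges to the left side of the lemma. By Cauchy–Schwarz and (V1), the right side is at most
$$\|T_l(K(\varphi_s))\|\,\big(\|U_l(\varphi_T)\|+Rs\big).$$
Apply (11) once more. ∎

### 3.3 From the direct images to $L$

Take $k$ so large that $L^k$ is very ample on the fibres. For a metric $H$ on $E_k$ with fibrewise orthonormal basis $s_j$, put
$$FS(H)=\frac1k\log\sum_j|s_j|^2_{h_0^k}\in\mathcal H .$$
This map reverses inequalities.

**Lemma 2.** *Let $H_t$ solve Donaldson's flow on $E_k$, and fix $T$. For all sufficiently small $\delta$,*
$$FS(H_T)\le\varphi^\delta_T+\max FS(H_0)+1 .$$

*Proof.* Put $\psi_t=FS(H_t)$. A local potential of $\omega_{\psi_t}$ is $\frac1k\log|\mathrm{ev}|^2_{H_t^*}$, where $\mathrm{ev}(x)\in E_k^*$ is evaluation at $x$ in a local frame of $L^k$.

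Let $\zeta$ be a local holomorphic section of $\pi$. Then $e=\mathrm{ev}\circ\zeta$ is a nowhere vanishing holomorphic section of $E_k^*$. Therefore
$$\Lambda\,\zeta^*\omega_{\psi_t}=\frac1k\Lambda\,dd^c\log|e|^2\ge\frac{(\mathcal K(H_t)^{\mathsf T}e,e)}{|e|^2}=\frac1k\,\partial_t\log|e|^2=\dot\psi_t\circ\zeta .$$
Minimizing over $\zeta$ and using (2), we get $\dot\psi_t\le K(\psi_t)$.

Choose $C'\ge0$ with $\log\rho(\psi_t)\ge-C'$ on $X\times[0,T]$. At a spatial maximum of $\psi_t-\varphi_t^\delta$ we have $K(\psi_t)\le K(\varphi^\delta_t)$ and $\rho(\psi_t)\le\rho(\varphi_t^\delta)$. So $\dot\psi_t-\dot\varphi^\delta_t\le\delta C'$ there. The maximum principle gives $\psi_T-\varphi_T^\delta\le\max\psi_0+\delta C'T$. ∎

The next lemma passes from a fixed level $k$ to the limit $l\to\infty$. Its error is a small multiple of the size of $U$, which is what allows long times.

**Lemma 3.** *There are numbers $\varepsilon_k\to0$ with the following property. Let $k$ be large, let $y\in B$, and let $U$ be a $G_k(0)$-self-adjoint endomorphism of $E_{k,y}$. Then the potential $\psi=FS(G_k(0)e^{-kU})$ on $X_y$ satisfies*
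$$\lim_{l\to\infty}\tau U_l(\psi)\ge\tau U-\varepsilon_k\,\tau|U|-1 .$$

*Proof.* Let $I$ be the Monge–Ampère energy on $X_y$, defined by $I(0)=0$ and $dI_\psi(u)=V^{-1}\int_{X_y} u\,\omega_\psi^n$. Applying (V1) and (11) to the path $t\psi$ shows that $\tau U_l(\psi)\to I(\psi)$.

Let $s_j$ be an orthonormal eigenbasis of $U$, with eigenvalues $\lambda_j$. Put
$$\psi_t=\frac1k\log\sum_je^{kt\lambda_j}|s_j|^2 .$$
The function $(\zeta,x)\mapsto\psi_{\operatorname{Re}\zeta}(x)$ is $\omega_0$-plurisubharmonic on $\mathbb C\times X_y$. So $t\mapsto I(\psi_t)$ is convex, as in [D2].

By the Bergman expansion, $\theta_k=N_k^{-1}\sum_j|s_j|^2$ tends to $1$ in $C^2(X_y)$, uniformly in $y$. Since $\psi_0=\frac1k\log(N_k\theta_k)$, we have $|\psi_0|\le1$ for large $k$, and
$$\varepsilon_k:=\sup_y\sup_{X_y}\Big|\frac{\omega_{\psi_0}^n}{\theta_k\,\omega_0^n}-1\Big|\longrightarrow0 .$$
Convexity now gives
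$$I(\psi_1)\ge I(\psi_0)+\frac1{N_kV}\sum_j\lambda_j\int_{X_y}|s_j|^2\,\frac{\omega^n_{\psi_0}}{\theta_k}\ge-1+\tau U-\varepsilon_k\,\tau|U|.\qquad∎$$

### 3.4 The escape rate of the flow

**Proposition 4.** *Put $\mathcal D(T)=\limsup_{\delta\to0}d(\varphi^\delta_T)$. Then $\limsup_{T\to\infty}\mathcal D(T)/T\le\sigma$.*

*Proof.* Fix a large $k$. By (V4), choose $H_0$ with $\|\mathcal K(H_0)\|\le\sigma_k':=\sigma_k+1/k$. Let $H_t$ be Donaldson's flow from $H_0$, and put $U=U(G_k(0),H_T)$. Below, $C_k$ denotes constants that may depend on $k$ and $H_0$, but not on $T,\delta,l,y,c$. By (V1) and (V3),
$$\|U\|\le\sigma'_kT+C_k,\qquad|\langle U\rangle-\bar\eta_kT|\le C_k.\tag{12}$$

Fix $T$ and take $\delta$ small enough for Lemma 2. Write $\varphi=\varphi_T^\delta$, $U_l=U_l(\varphi)$ and $r=RT$. The eigenvalues of $U_l$ lie in $[-r,r]$.

For $y\in B$ and $|c|\le r$, consider on $X_y$ the potential
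$$\psi^c=FS\big(G_k(0)e^{-k\min(U,c)}\big).$$
The inner product in this formula dominates both $H_T$ and $e^{-kc}G_k(0)$. So Lemma 2 gives $\psi^c\le\min(\varphi,c)+C_k$. By (V1),
$$\tau U_l(\psi^c)\le\tau\min(U_l,c)+C_k .$$
Lemma 3 then yields
$$\liminf_{l\to\infty}\tau\min(U_l,c)\ge\tau\min(U,c)-\varepsilon_k(\tau|U|+r)-C_k.\tag{13}$$

For real $x$ we have
$$\int_{-r}^r\min(x,c)\,dc\ge-\tfrac12(r-x)^2,$$
with equality when $|x|\le r$. Integrate (13) over $y\in B$ and $c\in[-r,r]$. By Fatou's lemma,
$$\limsup_{l\to\infty}\|r-U_l\|^2\le\|r-U\|^2+4r\big(\varepsilon_k(\|U\|+r)+C_k\big).\tag{14}$$
Also, by (V1), (11), (9) and (10),
$$\lim_{l\to\infty}\langle U_l\rangle=\int_0^T\!\!\int_X\dot\varphi^\delta_t\,d\mu_{\varphi_t^\delta}\,dt=\bar\eta\,T+O_T(\delta).$$

Expand the squares in (14) and use (12). Let $\delta\to0$, divide by $T^2$, and let $T\to\infty$. The result is
$$\limsup_{T\to\infty}\frac{\mathcal D(T)^2}{T^2}\le(\sigma_k')^2+2R\,|\bar\eta-\bar\eta_k|+4R\,\varepsilon_k(\sigma'_k+R).$$
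Now let $k\to\infty$. ∎

## 4. Proof of Theorem A

All $L^p$ norms below are taken with respect to $\mu_\varphi$ for the potential in question. Put
$$\alpha(T)=\liminf_{\delta\to0}\ \min_{0\le t\le T}\|K(\varphi_t^\delta)\|_{L^2}.$$
This function is nonincreasing. Let $\alpha$ be its limit as $T\to\infty$. We claim that $\alpha\le\sigma$.

Fix $0<S<T$. Choose $\delta_i\to0$ and $s_i\in[0,S]$ with $\|K(\varphi^{\delta_i}_{s_i})\|_{L^2}\to\alpha(S)$. By (9), on $[0,T]$ we have
$$\int_X\dot\varphi\, K\,d\mu_\varphi=\|K\|_{L^2}^2+O_T(\delta).$$
Applying Lemma 1 on $[s_i,T]$ and letting $i\to\infty$ gives
$$(T-S)\,\alpha^2\le(T-S)\,\alpha(T)^2\le\alpha(S)\big(\mathcal D(T)+RS\big).$$
Divide by $T$ and let $T\to\infty$. Proposition 4 gives $\alpha^2\le\alpha(S)\sigma$. Letting $S\to\infty$ proves the claim.

For each $j$, first choose $T_j$ with $\alpha(T_j)<\sigma+1/j$. By (9), we can then choose a small $\delta_j$ and a time $t_j\le T_j$ such that $\varphi_j=\varphi_{t_j}^{\delta_j}$ and $u_j=\dot\varphi^{\delta_j}_{t_j}$ satisfy
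$$\|K(\varphi_j)\|_{L^2}\le\sigma+\tfrac1j,\qquad\|K(\varphi_j)-u_j\|_{L^j}\le\tfrac1j,\qquad K(\varphi_j)\ge\min K(0)-\tfrac1j.\tag{15}$$

The measures $\nu_j=(u_j)_*\mu_{\varphi_j}$ are supported in $[-R,R]$. Let $\nu$ be a subsequential weak limit. By (15) and the case $p=1$ of (F2),
$$\int x^2\,d\nu\le\int x^2\,d\eta,\qquad w(c):=\int|x-c|\,d(\nu-\eta)\ge0\quad\text{for all }c .$$
Let $[-r,r]$ contain both supports. For $|x|\le r$ we have $\int_{-r}^r|x-c|\,dc=r^2+x^2$. Hence $\int_{-r}^rw(c)\,dc\le0$. Since $w$ is continuous and nonnegative, $w\equiv0$. As $w''=2(\nu-\eta)$ in the sense of distributions, $\nu=\eta$.

Thus $\nu_j\to\eta$ weakly. The supports are uniformly bounded, so the convergence holds in every $W_p$ with $p<\infty$. By the middle inequality of (15), $K(\varphi_j)_*\mu_{\varphi_j}\to\eta$ in every such $W_p$.

The reference metric $h_0$ was arbitrary. For each $i$, use (F3) to choose a reference metric with $\min K>\eta_{\min}-1/i$. The construction above then gives a metric with
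$$W_i(K_*\mu,\eta)\le1/i,\qquad \eta_{\min}\geq\min K>\eta_{\min}-2/i .$$
Since $W_p\le W_i$ for $p\le i$, these metrics prove Theorem A. ∎

## 5. Proof of Theorem B

### 5.1 A symplectic lower bound

We use the following theorem of Taubes [T]. Let $(M,\Omega)$ be a closed symplectic four-manifold, oriented by $\Omega^2$, with $b_2^+>1$. Then its canonical class satisfies $K_\Omega\cdot[\Omega]\ge0$.

**Proposition 5.** *Let $X=B\times C$, where $B$ and $C$ are curves of genera $g_B\ge1$ and $g_C\ge2$. Put $S=B\times\{\mathrm{pt}\}$ and $F=\{\mathrm{pt}\}\times C$. For every relatively ample $L$ and every $\varphi\in\mathcal H$,*
$$\max_XK(\varphi)\ge L\cdot S-\frac{g_B-1}{g_C-1}\,L\cdot F .$$

*Proof.* Split $TX$ into the vertical bundle and its $\omega_\varphi$-orthogonal complement. In this splitting,
$$\omega_\varphi=\omega_{\rm vert}+K(\varphi)\,\pi^*\omega_B .$$
For any constant $t>\max K(\varphi)$, the closed form $\Omega=\omega_\varphi-t\pi^*\omega_B$ is positive vertically and negative horizontally. So $\Omega$ is symplectic, and it induces the orientation opposite to the complex one. For this orientation, $b_2^+=1+2g_Bg_C>1$.

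An $\Omega$-compatible almost complex structure is obtained by reversing the complex structure on the horizontal bundle. Therefore
$$K_\Omega=(2g_C-2)S-(2g_B-2)F,\qquad[\Omega]=L-tF .$$
In terms of the usual complex intersection numbers, Taubes's inequality reads
$$-\big((2g_C-2)S-(2g_B-2)F\big)\cdot(L-tF)\ge0 .$$
This is $(g_C-1)(t-L\cdot S)+(g_B-1)\,L\cdot F\ge0$. Let $t$ decrease to $\max K(\varphi)$. ∎

In both examples below, $L$ is nef and $L^2=0$. So $(X,L)$ is semistable, and $\eta_{\min}=\eta_{\max}$. By (10), this common value is $L^2/(2\,L\cdot F)=0$.

### 5.2 The first example

Let $B$ be an elliptic curve with origin $o$ and flat form $\omega_B$ of area one. Let $u:C\to B$ be a double cover branched at two points, so $g_C=2$. Put
$$f:B\times C\to B,\quad f(z,x)=u(x)-z,\qquad L=f^*\mathcal O_B(o).$$
Then $L$ is nef, $L^2=0$, $L\cdot F=2$ and $L\cdot S=1$. Proposition 5 gives $\max K\ge1$, and (10) gives $\min K\le0$. Hence, for every metric,
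$$\sup_X|K-c|\ge\max\{c,1-c\}=\max\{|c|,|1-c|\}.$$

Conversely, let $\beta_0$ be an area form on $C$ of total area $2$. For $0<\varepsilon<1$ put $\beta_\varepsilon=(1-\varepsilon)u^*\omega_B+\varepsilon\beta_0$. The form
$$f^*\omega_B+\mathrm{pr}_C^*(\beta_\varepsilon-u^*\omega_B)$$
represents $c_1(L)$ and restricts to $\beta_\varepsilon>0$ on the fibres. Computing the Schur complement gives
$$K=1-\frac{u^*\omega_B}{\beta_\varepsilon}\in\Big[-\frac{\varepsilon}{1-\varepsilon},\,1\Big].$$
Letting $\varepsilon\to0$ proves part 1.

### 5.3 The stable example

The next lemma uses the degeneration method of Ciliberto and Kouvidakis [CK]. It relies on Nagata's theorem [N]: a plane curve of degree $e$ with multiplicity at least $s\ge1$ at each of $16$ very general points satisfies $e>4s$.

**Lemma 6.** *Let $B$ be a very general curve of genus $16$. On $B\times B$, let $f_1,f_2$ be fibres of the two projections and $\Delta$ the diagonal. Then $N=5(f_1+f_2)-\Delta$ satisfies $N^2=0$ and $N\cdot Z>0$ for every curve $Z$.*

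*Proof.* Since $\Delta^2=-30$, we have $N\cdot f_i=4$, $N\cdot\Delta=40$ and $N^2=0$.

We first claim that if $a\ge1$ and $d(f_1+f_2)-a\Delta$ is numerically equivalent to an effective divisor, then $d>5a$. For fixed $(d,a)$, this effectivity is a closed condition on the curve. So it suffices to prove the claim for the geometric generic fibre of one family.

Choose $16$ very general points $\{p_i,q_i\}$ of $\mathbb P^2=\operatorname{Sym}^2\mathbb P^1$. Let $B_0$ be the nodal curve obtained from $\mathbb P^1$ by identifying each $p_i$ with $q_i$. Let $\mathcal B\to\operatorname{Spec}\mathbb C[[t]]$ be a smoothing of $B_0$ with regular total space.

An effective divisor as in the claim gives a nonzero section of $(M_1\boxtimes M_2)(-a\Delta)$, with $\deg M_i=d$, over some field $\mathbb C((t^{1/e}))$. After this base change, $\mathcal B$ has only $A_{e-1}$ singularities, so each $M_i^{e}$ extends to a line bundle on it. Replacing the section by its $e$-th power multiplies both $d$ and $a$ by $e$. We may therefore assume that the $M_i$ extend.

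Let $\mathcal Y$ be the blow-up of $\mathcal B\times_{\mathbb C[[t]]}\mathcal B$ along the ideal $\mathcal I$ of the diagonal. This ideal is invertible except at the diagonal points over the nodes. There the threefold is $\{xy=x'y'\}$, the ideal is $(x-x',y-y')$, and the blow-up is a small resolution. So the central fibre $\mathcal Y_0$ is irreducible, generically reduced and Cohen–Macaulay, hence integral. Semicontinuity in the base-changed family gives a nonzero section of $(M_1\boxtimes M_2)\otimes(\mathcal I\mathcal O_{\mathcal Y})^a$ on $\mathcal Y_0$.

On $\mathbb P^1\times\mathbb P^1$, the ideal $\mathcal I$ generates the ideal of the diagonal times the maximal ideals of the $32$ points $(p_i,q_i)$ and $(q_i,p_i)$. So the blow-up of these points maps birationally to $\mathcal Y_0$. Pulling back the section gives a curve of bidegree $(d-a,d-a)$ with multiplicity at least $a$ at all $32$ points.

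Its push-forward to $\mathbb P^2$ has degree $2(d-a)$ and multiplicity at least $2a$ at the $16$ chosen points. Nagata's theorem gives $2(d-a)>8a$. This proves the claim.

For very general $B$, the Néron–Severi group of $B\times B$ is generated by $f_1,f_2,\Delta$. Let $Z$ be a curve and $Z'$ its image under the exchange of factors. Then $Z+Z'\equiv d(f_1+f_2)-a\Delta$ for some integers $d,a$, and
$$N\cdot Z=4(d-5a).$$
If $a\ge1$, this is positive by the claim. If $a\le0$, then $d-a=Z\cdot(f_1+f_2)>0$, so again $d>5a$. ∎

Take $B$ as in Lemma 6. Let $u:C\to B$ be a double cover branched at $20$ points, so $g_C=41$. On $X=B\times C$ put
$$L=(\mathrm{id}\times u)^*\mathcal O(N).$$
The map $\mathrm{id}\times u$ is finite, so $L^2=0$ and $L\cdot Y>0$ for every curve $Y$. Thus $(X,L)$ is stable. Since $L\cdot S=4$ and $L\cdot F=8$, Proposition 5 gives
$$\max_XK(\varphi)\ge4-\frac{15}{40}\cdot8=1$$
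for every $\varphi\in\mathcal H$. This proves part 2. ∎
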